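\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[linesnumbered,vlined,ruled]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{challenge}{Challenge}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\romanitems}{\renewcommand{\labelenumi}{{\rm (}\roman{enumi}\/{\rm )}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\Csp}{\mathcal{C}_{\textup{sp}}}
\newcommand{\va}{{\boldsymbol a}}
\newcommand{\vu}{{\boldsymbol u}}
\newcommand{\vv}{{\boldsymbol v}}
\newcommand{\w}{{\boldsymbol w}}
\newcommand{\z}{{\boldsymbol z}}
\newcommand{\set}[2]{\left\{\,#1 \mid #2\,\right\}}
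\newcommand{\poly}{{\rm poly}}
\newcommand{\sparse}{\textup{sp}}
\newcommand{\Hom}{\textup{Hom}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{Factoring Polynomials with Sparse Divisors\\ in Deterministic Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f$ be an $n$-variate polynomial of degree~$d$ over~$\Q$, and let~$t$ be a given bound on the number of terms of its divisors.
We show that~$f$ can be factored completely and \emph{deterministically} in time polynomial in~$n$, $d$, $t$, and the bit length of its coefficients.
The input may be a whitebox or a blackbox, and there is no restriction on the individual degrees.
We obtain deterministic polynomial-time factoring for
\begin{enumerate}
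\item products of two, or any constant number of, sparse irreducible polynomials,
\item every class of polynomials for which a polynomial bound on the sparsity of divisors holds,
\item polynomials with a saturated Newton polytope.
\end{enumerate}
Result~1 answers, over~$\Q$, a question of Bhargava, Saraf, and Volkovich that was highlighted by Dutta, Sinhababu, and Thierauf.
The best previous deterministic bound was subexponential, already for two factors.

Our algorithm needs no projection that preserves irreducibility or coprimality.
We show that the logarithmic derivatives of the factors project into computable spaces of small dimension, however badly the factors split.
List recovery of Reed--Solomon codes then finds their monomials, and linear algebra finds the factors.
\end{abstract}

\section{Introduction}

A polynomial is \emph{$s$-sparse} if it has at most~$s$ terms.
Identity testing and interpolation of sparse polynomials are in deterministic polynomial time~\cite{KS01}.
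For \emph{factoring}, efficient algorithms have been known since the work of von zur Gathen and Kaltofen~\cite{GK85} and of Kaltofen and Trager~\cite{KT90}; see~\cite{DH23} for recent ones.
All of them are randomized.

There are two separate difficulties.
The first is structural: the factors of a sparse polynomial can have many more terms than the polynomial itself, and good bounds are not known.
The second is algorithmic: even when we are promised that all the factors are sparse, it is not clear how to find them without randomness.
Dutta, Sinhababu, and Thierauf~\cite{DST24} single out the simplest instance of the second difficulty, which they attribute to Bhargava, Saraf, and Volkovich~\cite{BSV20}.

\begin{challenge}[Products of sparse polynomials \cite{BSV20,DST24}]\label{ch:product}
Recover two, or more, unknown sparse irreducible polynomials from a blackbox for their product, in deterministic polynomial time.
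\end{challenge}

Even a quasi-polynomial-time algorithm for two factors is listed as open in~\cite{DST24}.
Behind this lies a more general question.
Define the \emph{divisor sparsity}~$\sigma(f)$ as the largest number of terms of a divisor of~$f$, irreducible or not.
The sparsity bound of~\cite{BSV20} is a bound on this quantity.

\begin{challenge}[From sparsity bounds to algorithms]\label{ch:bound}
Given $f$ and a bound $t \ge \sigma(f)$, factor~$f$ in deterministic time polynomial in~$t$, the degree, and the size of~$f$.
\end{challenge}

We solve Challenge~\ref{ch:bound} over~$\Q$, and with it Challenge~\ref{ch:product} for any constant number of factors.
We first describe where the known approaches stop.

\paragraph{Irreducibility projection.}
The randomized algorithms restrict~$f$ to a random plane.
By the effective Hilbert Irreducibility Theorem, the irreducible factors stay irreducible and distinct.
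Dutta, Sinhababu, and Thierauf~\cite{DST24} reduce the computation of sparse factors to a derandomization of this step, together with identity tests and divisibility tests.
They derandomize it for factors of constant degree, and so compute these factors of a sparse polynomial in quasi-polynomial time, a bound due to Kumar, Ramanathan, and Saptharishi~\cite{KRS24}.
For factors of large degree, the known constructions go through constant-depth circuits and take subexponential time~\cite{BKRSS25,BKRRSS25}.

\paragraph{Bounded individual degree.}
Let every variable have degree at most~$\delta$ in an $s$-sparse polynomial~$f$.
Polynomial-time algorithms for $\delta=1$ and $\delta=2$ are due to Shpilka and Volkovich~\cite{SV10} and Volkovich~\cite{Vol17}.
Bhargava, Saraf, and Volkovich~\cite{BSV20} proved $\sigma(f) \le s^{O(\delta^2\log n)}$, and showed that a bound~$t$ on~$\sigma(f)$ yields an algorithm with running time $(nt)^{\poly(\delta)}$.
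Chuyoon and Shpilka~\cite{CS26} find the sparse divisors in time $\poly(n,\delta!,s^{\delta})$, and factor a product of~$k$ sparse irreducible polynomials in time $\poly(n,\delta^\delta,s^{\delta\log k},k^\delta)$.
Bhattacharjee, Kothary, Rai, and Saraf~\cite{BKRS26} compute a list of circuits that contains all the factors in time $\poly(n,\delta!,s^\delta)$.

These bounds are exponential in~$\delta$ for two reasons.
To keep the factors coprime, one has to hit resultants, which can have $s^{\Theta(\delta)}$ terms.
And when a factor splits under the projection, one searches through subsets of the pieces to put it together again.

\paragraph{Divisibility testing.}
Candidate factors usually have to be checked by a division.
No deterministic polynomial-time test is known for whether one sparse polynomial divides another; see~\cite{DST24,BKRS26}.

\subsection{Our results}

All our algorithms are deterministic.
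We write~$n$ for the number of variables, $d$ for the total degree, and~$b$ for the bit length of the coefficients of the input.
Running times count bit operations.

\paragraph{Polynomials with sparse divisors.}
In Theorem~\ref{thm:main} we show that, given~$f$ and $t \ge \sigma(f)$, the irreducible factors of~$f$ and their multiplicities can be computed in time $\poly(n,d,t,b)$.
This has the following consequences.
\begin{itemize}
\item
A product of~$k$ irreducible $s$-sparse polynomials, not necessarily distinct, can be factored in time $\poly(n,d,s^k,b)$ (Corollary~\ref{cor:product}).
The exponent does not depend on any degree.
\item
Every bound on the divisor sparsity of a class of polynomials gives a deterministic factoring algorithm for the class with polynomial overhead (Corollary~\ref{cor:bound}).
\item
A polynomial whose exponent vectors are all the lattice points of its Newton polytope can be factored in polynomial time (Corollary~\ref{cor:newton}).
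\end{itemize}

\paragraph{A gap test for irreducibility.}
In Theorem~\ref{thm:gap} we distinguish, in polynomial time, an irreducible sparse polynomial from a product of two nonconstant sparse polynomials.
The two polynomials need not be irreducible, and nothing is assumed about the other divisors.

\paragraph{Scope.}
The bound~$t$ is a promise that we cannot verify.
So we do not obtain a general irreducibility test for sparse polynomials.
The bound must also cover reducible divisors, and therefore Challenge~\ref{ch:product} remains open for an unbounded number of factors.

\paragraph{The method.}
Consider $f = gh$ with sparse $g$ and~$h$.
The set of divisors of~$f$ has no useful linear structure.
But the vector $h\,\nabla g = f\,\nabla g/g$ is sparse too, and it depends additively on~$g$.
The algorithm has four steps.
\begin{enumerate}
\item
Project~$f$ to two variables and factor it.
The images of~$g$ and~$h$ may split into many dense pieces and may share pieces.
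Nevertheless, the image of $h\,\partial g/\partial z_j$ lies in a space of dimension at most~$d$ that we can write down.
\item
In a space of small dimension, the sparse vectors \emph{together} use only few monomials.
So each projection gives a short list that contains the projected exponents of $h\,\partial g/\partial z_j$.
\item
We choose the projections so that the images of one exponent vector form a Reed--Solomon codeword.
List recovery gives a small set of $n$-variate monomials that contains the true ones.
\item
On this set we solve the differential equation of Ruppert and Gao exactly.
Then we separate the solutions that belong to single factors, and integrate them.
\end{enumerate}
Step~4 needs divisibility tests, but only ones whose quotient is sparse whenever we need a positive answer.
Steps~2 and~3 provide such tests as well.

Several of the ingredients are known.
The differential equation is due to Ruppert~\cite{Rup86} and was turned into a factoring algorithm by Gao~\cite{Gao03}; see~\cite{Sha07} for many variables.
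Logarithmic derivatives are the standard tool to recombine factors~\cite{Hoe02,BHKS09}, also for sparse bivariate polynomials~\cite{Wei10}.
The projections are those of Klivans and Spielman~\cite{KS01}.
Step~2 is the sparse certificate argument of Nagamochi and Ibaraki~\cite{NI92}, in the linear form used for code sparsification~\cite{KPS25}.
Step~3 is Sudan's algorithm~\cite{Sud97}; list recovery has been used to identify supports in group testing~\cite{INR10}.
What is new is that these tools together solve the equation when the support of the solution is unknown.
We also need a new way to extract the factors, since Gao's method uses gcd computations that we do not know how to derandomize.

\section{Preliminaries}

Polynomials are over~$\Q$ unless stated otherwise, with variables $\z = (z_1,\dots,z_n)$.
We write $\partial_j = \partial/\partial z_j$ and $\nabla g = (\partial_1 g,\dots,\partial_n g)$.
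The \emph{support} $\supp(f) \subseteq \N^n$ is the set of exponent vectors of the terms of~$f$, and $\sparse(f) = |\supp(f)|$.
As in~\cite{DST24}, let $\calP(n,d)$ be the set of $n$-variate polynomials of degree at most~$d$, let $\Hom[f]$ be the homogeneous component of~$f$ of highest degree, and let
\[
\Csp(s,n,d) = \set{f \in \calP(n,d)}{\sparse(f) \le s}.
\]
For $f \ne 0$, the divisor sparsity is
\[
\sigma(f) = \max \set{\sparse(g)}{g \in \Q[\z] \text{ divides } f}.
\]
In particular, $\sparse(f) \le \sigma(f)$.
Irreducible factors are computed up to nonzero scalars.

Polynomials are given as lists of terms, and vector spaces by spanning sets.
\emph{Polynomial time} means polynomial in the length of the input, in the degrees of the input polynomials, and in the \emph{values} of the integer parameters.

\subsection{Basics of factoring and interpolation}

We use the following three known results.

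\begin{lemma}[Bivariate factoring]\label{lem:bivariate}
A polynomial in at most two variables over~$\Q$ can be factored in deterministic time polynomial in its degree and the bit length of its coefficients~{\rm\cite{LLL82,Kal85}}.
Over a prime field~$\F_p$, it can be factored in deterministic time polynomial in its degree and~$p$~{\rm\cite{Len85}}.
\end{lemma}

\begin{theorem}[Sparse interpolation \cite{KS01}]\label{thm:KS}
The terms of $f \in \Csp(s,n,d)$ can be computed from a blackbox for~$f$ in deterministic time $\poly(s,n,d,b)$.
\end{theorem}

\begin{lemma}[Coefficients of divisors \cite{Mah62}]\label{lem:mahler}
Let $0 \ne f \in \mathbb{Z}[\z]$ have degree at most~$d$, and let~$g$ divide~$f$ in~$\mathbb{Z}[\z]$.
Then $\|g\|_1 \le 2^{nd}\, \|f\|_1$, where $\|\cdot\|_1$ is the sum of the absolute values of the coefficients.
\end{lemma}

\subsection{Monomial substitutions}

For $\w \in \N^n$, let $\varphi_\w : \Q[\z] \to \Q[x]$ be the substitution $z_j \mapsto x^{w_j}$.
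It maps $\z^\va$ to $x^{\langle \w,\va\rangle}$.
By the chain rule,
\begin{equation}\label{eq:chain}
x\, \varphi_\w(g)' = \varphi_\w\Big(\sum_{j=1}^n w_j z_j\, \partial_j g\Big).
\end{equation}

For a prime~$p$ and $\beta \in \F_p$, let $\w_\beta \in \{0,\dots,p-1\}^n$ be the vector that represents $(1,\beta,\dots,\beta^{n-1})$, and write $\varphi_\beta = \varphi_{\w_\beta}$.
To $\va \in \N^n$ we associate the polynomial $P_\va(X) = \sum_j a_j X^{j-1} \in \F_p[X]$.
Then
\begin{equation}\label{eq:RS}
\langle \w_\beta, \va \rangle \equiv P_\va(\beta) \pmod p .
\end{equation}

\begin{lemma}[\cite{KS01}]\label{lem:collision}
Let $p > D$ be a prime, $u \in \Csp(T,n,D)$, and $\va \in \supp(u)$.
For all but at most~$nT$ values $\beta \in \F_p$, the monomial $x^{\langle \w_\beta,\va\rangle}$ occurs in~$\varphi_\beta(u)$, and in particular $\varphi_\beta(u) \ne 0$.

Moreover, given a finite set $A \subseteq \N^n$ of vectors with entries at most~$D$, we can compute in time $\poly(n,D,|A|)$ a vector $\w \in \N^n$ with entries at most $\poly(n,D,|A|)$ such that $\va \mapsto \langle \w,\va\rangle$ is injective on~$A$.
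\end{lemma}

\begin{proof}
Let $\va \ne \va'$ have entries less than~$p$.
Then $P_\va - P_{\va'}$ is nonzero of degree less than~$n$.
By~(\ref{eq:RS}), we have $\langle \w_\beta,\va\rangle = \langle \w_\beta,\va'\rangle$ for fewer than~$n$ values~$\beta$.
For the first claim, sum over all $\va' \in \supp(u) \setminus \{\va\}$.
For the second, take the least prime $p > \max(D, n|A|^2)$ and try all~$\w_\beta$.
\end{proof}

\subsection{Logarithmic derivatives}

Fix a nonconstant polynomial~$f$.
For a divisor~$g$ of~$f$, define the vector of polynomials
\[
\Lambda(g) = \frac{f}{g}\, \nabla g .
\]
Its entries have degree less than~$\deg f$.
Euler's identity for homogeneous polynomials gives, for nonconstant~$g$,
\begin{equation}\label{eq:euler}
\Hom\Big[\sum_{j=1}^n z_j\, \Lambda(g)_j\Big] = \deg(g)\, \Hom[f].
\end{equation}
We call $\vu \in \Q[\z]^n$ \emph{closed} if $\partial_k(u_j/f) = \partial_j(u_k/f)$ for all $j,k$.
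Equivalently,
\begin{equation}\label{eq:closed}
f\,(\partial_k u_j - \partial_j u_k) = u_j\, \partial_k f - u_k\, \partial_j f \qquad \text{for all } j,k .
\end{equation}
These equations are linear in~$\vu$, and every~$\Lambda(g)$ satisfies them.

An \emph{absolute factor} of~$f$ is an irreducible factor over the algebraic closure~$\Qbar$, scaled to have leading coefficient~$1$ in a fixed monomial order.
An irreducible $g \in \Q[\z]$ is a scalar times the product of its absolute factors.
These are distinct and form one orbit under the Galois group of $\Qbar/\Q$.

The \emph{pole order} of~$\vu/f$ at an absolute factor~$G$ is the largest multiplicity of~$G$ in the reduced denominator of an entry.
We say that~$\vu/f$ has \emph{simple poles} if all pole orders are at most~$1$.
The next lemma is essentially due to Ruppert~\cite{Rup86}.
We include a proof of the version that we need.

\begin{lemma}[Closed vectors]\label{lem:ruppert}
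Let $\vu$ be closed, with entries of degree less than~$\deg f$, and let~$\vu/f$ have simple poles.
Then there are unique $r_G \in \Qbar$ such that
\[
\frac{\vu}{f} = \sum_G r_G\, \frac{\nabla G}{G},
\]
where~$G$ runs over the absolute factors of~$f$.
We have $r_G = 0$ if and only if~$\vu/f$ has no pole at~$G$.
\end{lemma}

\begin{proof}
Fix~$G$, and let~$\calO$ be the ring of rational functions over~$\Qbar$ that have no pole at~$G$.
Choose~$k$ with $\partial_k G \ne 0$.
Then~$\partial_k G$ is a unit of~$\calO$.
Write $u_j/f = a_j/G$ with $a_j \in \calO$.
Since~$\vu$ is closed,
\[
a_j\,\partial_k G - a_k\, \partial_j G = G\,(\partial_k a_j - \partial_j a_k).
\]
Hence, for $\rho = a_k/\partial_k G \in \calO$, we have $u_j/f \in \rho\, \partial_j G/G + \calO$ for all~$j$.
Using again that~$\vu$ is closed, we get $(\partial_k\rho\; \partial_j G - \partial_j \rho\; \partial_k G)/G \in \calO$.
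That is, $D_j \rho \in G\calO$ for the derivations
\[
D_j = \partial_j - \frac{\partial_j G}{\partial_k G}\, \partial_k , \qquad j \ne k.
\]
As $D_j G = 0$, they act on the field $\calO/G\calO$.
This field is a finite extension of $\Qbar(z_j : j \ne k)$, and~$D_j$ extends~$\partial_j$.
The class of~$\rho$ is annihilated by all~$D_j$.
So the coefficients of its monic minimal polynomial are annihilated by all~$\partial_j$ with $j \ne k$, and are constants.
Thus $\rho \equiv r_G \pmod G$ for some $r_G \in \Qbar$, and $\vu/f - r_G \nabla G/G$ has no pole at~$G$.

It follows that $\vu/f - \sum_G r_G \nabla G/G$ is a vector of polynomials.
Its product with~$f$ has degree less than~$\deg f$, so it is zero.
The remaining claims hold because $\nabla G/G$ has a pole at~$G$ and at no other absolute factor.
\end{proof}

\section{Computing the supports}\label{sec:support}

Suppose that the projections of an unknown sparse polynomial lie in known spaces of small dimension.
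We show how to compute a small set that contains its support.
Then we give three applications.

\subsection{Sparse polynomials in spaces of small dimension}

Finding a sparsest nonzero vector in a given space is hard in general.
But it is easy to cover all sparse vectors at once.

\begin{lemma}[Covering the sparse vectors]\label{lem:cover}
Given a space $K \subseteq \Q[x]$ of dimension at most~$m$ and a number~$T$, we can compute in polynomial time a set $L \subseteq \N$ of size at most~$mT$ that contains the support of every $T$-sparse polynomial in~$K$.
\end{lemma}

\begin{proof}
Let~$c_k$ be the linear functional on~$K$ that gives the coefficient of~$x^k$, and let $N_0 = \set{k}{c_k \ne 0}$.
For $i = 1,\dots,T$, choose $B_i \subseteq N_{i-1}$ such that $(c_k)_{k \in B_i}$ is a basis of $\spn\set{c_k}{k \in N_{i-1}}$, and put $N_i = N_{i-1} \setminus B_i$.
The sets~$B_i$ are disjoint and have size at most~$m$.
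Let~$L$ be their union.

Suppose that $u \in K$ and $c_k(u) \ne 0$ for some $k \notin L$.
Then $k \in N_{i-1}$ for every~$i$, so~$c_k$ is a linear combination of the functionals indexed by~$B_i$.
Hence~$u$ has a term with exponent in~$B_i$, for every~$i$.
Together with~$x^k$, these are $T+1$ terms.
\end{proof}

\begin{theorem}[Support recovery]\label{thm:support}
Let $m,T,D \ge 1$, and let $p > \max(D, 16nmT)$ be a prime.
For every $\beta \in \F_p$, let a space $K_\beta \subseteq \Q[x]$ of dimension at most~$m$ be given.
In polynomial time we can compute a set~$V$ of at most~$4mT$ exponent vectors of degree at most~$D$ with the following property.
For every $u \in \Csp(T,n,D)$,
\[
\varphi_\beta(u) \in K_\beta \text{ for at least } 3p/4 \text{ values } \beta
\quad\implies\quad \supp(u) \subseteq V .
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:cover} to each~$K_\beta$ and reduce the resulting set modulo~$p$.
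This gives lists $L_\beta \subseteq \F_p$ of size at most $\ell = mT$.
We run Sudan's algorithm~\cite{Sud97} on these lists, as in Algorithm~\ref{algo:support}.

\begin{algorithm}[htb]
\caption{{\sc Support}}\label{algo:support}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{Parameters $n,m,T,D,p$ and spaces $K_\beta$, for $\beta \in \F_p$.}
\Output{A set $V$ of exponent vectors.}
\BlankLine
\For{$\beta \in \F_p$}{
Compute $L_\beta \subseteq \F_p$ from $K_\beta$ \tcc*[r]{by Lemma~\ref{lem:cover}}
}
Find $0 \ne R \in \F_p[X,Y]$ with $\deg_X R \le p/4$ and $\deg_Y R \le 4mT$ such that $R(\beta,\gamma) = 0$ for all $\beta \in \F_p$ and $\gamma \in L_\beta$\;
Factor $R$ \tcc*[r]{by Lemma~\ref{lem:bivariate}}
\Return{all $\va \in \N^n$ of degree at most $D$ such that $Y - P_\va(X)$ divides $R$}
\end{algorithm}

The polynomial~$R$ exists because it has $(\lfloor p/4 \rfloor+1)(4\ell+1) > p\ell$ coefficients, on which we impose at most~$p\ell$ homogeneous linear conditions.
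Since $p > D$, the vector~$\va$ is determined by~$P_\va$.
So we return at most $\deg_Y R \le 4\ell$ vectors.

Let~$u$ be as in the statement and $\va \in \supp(u)$.
By Lemma~\ref{lem:collision}, for at least $3p/4 - nT > p/2$ values~$\beta$, the polynomial~$\varphi_\beta(u)$ lies in~$K_\beta$ and contains the monomial $x^{\langle \w_\beta,\va\rangle}$.
Since~$\varphi_\beta(u)$ is $T$-sparse, we get $P_\va(\beta) \in L_\beta$ for these~$\beta$, by~(\ref{eq:RS}).
Hence $R(X,P_\va(X))$ has more than~$p/2$ roots.
Its degree is at most $p/4 + 4\ell(n-1) < p/2$.
So it is zero, $Y - P_\va(X)$ divides~$R$, and $\va \in V$.

The running time is that of linear algebra over~$\Q$ and~$\F_p$ and of one bivariate factorization over~$\F_p$.
\end{proof}

In the applications we always take the least admissible prime~$p$.
If a nonzero $B \in \Csp(T,n,D)$ is given, then $\varphi_\beta(B) = 0$ for at most $nT < p/4$ values~$\beta$, by Lemma~\ref{lem:collision}.
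So it suffices to define~$K_\beta$ when $\varphi_\beta(B) \ne 0$, and to put $K_\beta = 0$ otherwise.

\subsection{Supports of logarithmic derivatives}

The next lemma takes the place of the Hilbert Irreducibility Theorem.

\begin{lemma}[Logarithmic derivatives]\label{lem:logsupport}
Given a nonconstant $f \in \Csp(T,n,d)$, we can compute in polynomial time a set~$V$ of at most~$4ndT$ exponent vectors of degree less than~$\deg f$ with the following property.
For every divisor~$g$ of~$f$, every $T$-sparse entry of~$\Lambda(g)$ has its support in~$V$.
\end{lemma}

\begin{proof}
Fix $j \in [n]$.
We apply Theorem~\ref{thm:support} with $m = D = d$.
Let~$\beta$ be such that $\varphi_\beta(f) \ne 0$, and write $\w = \w_\beta$.
Let $\psi: \Q[\z] \to \Q[x,y]$ be the substitution
\[
z_j \mapsto y, \qquad z_i \mapsto x^{w_i} \quad\text{for } i \ne j .
\]
We get~$\varphi_\beta$ from~$\psi$ by setting $y = x^{w_j}$.
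So $H = \psi(f)$ is nonzero, and it has degree at most~$dp$.
We factor~$H$ by Lemma~\ref{lem:bivariate}.
Let $q_1,\dots,q_r$ be its distinct irreducible factors that depend on~$y$.
Then $r \le \deg_y H \le d$.
Define
\[
K_\beta = \spn\set{\Big(\frac{H}{q_k}\, \partial_y q_k\Big)\Big|_{y = x^{w_j}}}{k \in [r]} .
\]

Let~$g$ divide~$f$.
Then~$\psi(g)$ divides~$H$, so $\psi(g) = c(x) \prod_k q_k^{\nu_k}$ for some $c \in \Q[x]$ and $\nu_k \in \N$.
Since $\psi(\partial_j g) = \partial_y \psi(g)$, we have
\[
\psi(\Lambda(g)_j) = H\, \frac{\partial_y \psi(g)}{\psi(g)} = \sum_{k=1}^r \nu_k\, \frac{H}{q_k}\, \partial_y q_k .
\]
Hence $\varphi_\beta(\Lambda(g)_j) \in K_\beta$.
Theorem~\ref{thm:support} gives a set of size at most~$4dT$ that works for the $j$-th entries.
We take the union over all~$j$ and discard the vectors of degree at least~$\deg f$.
\end{proof}

Note that we did not need~$\psi(g)$ to be irreducible, squarefree, or coprime to~$\psi(f/g)$.

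\subsection{Division and integration}

We cannot compute all the multiples of a sparse polynomial in a given space.
But we can compute a subspace that consists of multiples and contains all those with a sparse quotient.

\begin{lemma}[Division]\label{lem:division}
Given $0 \ne B \in \Csp(T,n,D)$ and $A_1,\dots,A_m \in \calP(n,D)$, we can compute in polynomial time a subspace $Z \subseteq \Q^m$ such that
\begin{enumerate}\romanitems
\item if $\lambda \in Z$, then $B$ divides $\sum_l \lambda_l A_l$,
\item if $\sum_l \lambda_l A_l = Bq$ for a $T$-sparse polynomial~$q$, then $\lambda \in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\varphi_\beta(B) \ne 0$, let~$K_\beta$ be the space of all $h \in \Q[x]$ such that $\varphi_\beta(B)\, h$ lies in the span of $\varphi_\beta(A_1),\dots,\varphi_\beta(A_m)$.
It has dimension at most~$m$ and can be computed by linear algebra.
For every~$q$ as in~(ii) we have $\deg q \le D$ and $\varphi_\beta(q) \in K_\beta$.
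So Theorem~\ref{thm:support} gives a set~$V$ that contains the supports of all these~$q$.

We solve the linear system $\sum_l \lambda_l A_l = Bq$ for~$\lambda$ and a polynomial~$q$ supported in~$V$.
The projection~$Z$ of the solution space to~$\lambda$ has both properties.
\end{proof}

\begin{lemma}[Integration]\label{lem:integration}
Given $0 \ne f \in \Csp(t,n,d)$ and $\vu \in \Q[\z]^n$, consider the equation
\begin{equation}\label{eq:integration}
f\, \nabla h = h\, \vu .
\end{equation}
There is a polynomial-time algorithm that either outputs a nonzero solution~$h$ or fails.
It does not fail if there is a nonzero solution in $\Csp(t,n,d)$.
A nonzero solution is unique up to a scalar.
\end{lemma}

\begin{proof}
The quotient of two nonzero solutions has gradient zero, so it is constant.

Let $\varphi_\beta(f) \ne 0$ and $\w = \w_\beta$.
Let~$K_\beta$ be the space of all $H \in \Q[x]$ of degree at most~$dp$ with
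\[
\varphi_\beta(f)\; x H' = H\; \varphi_\beta\Big(\sum_j w_j z_j u_j\Big).
\]
By the same argument, $\dim K_\beta \le 1$.
By~(\ref{eq:chain}), every solution $h \in \calP(n,d)$ of~(\ref{eq:integration}) has $\varphi_\beta(h) \in K_\beta$.
We apply Theorem~\ref{thm:support} with $m=1$, $T=t$, and $D=d$, and solve the linear system~(\ref{eq:integration}) for~$h$ supported in the resulting set.
\end{proof}

\section{Computing the factors}\label{sec:factors}

We first compute the span of the vectors~$\Lambda(g)$, for the irreducible factors~$g$ of the highest multiplicity.
Then we find the individual vectors in this span and recover the factors from them.

In Sections~\ref{sec:closed} to~\ref{sec:separate}, let $f \in \Csp(t,n,d)$ be nonconstant and not divisible by a variable.
Write
\[
f = c\, g_1^{e_1} \cdots g_r^{e_r}
\]
with $c \in \Q$ and pairwise non-associate irreducible polynomials~$g_i$.
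We use the following objects, which can all be computed in polynomial time.
\begin{itemize}
\item
The set~$V$ is obtained from Lemma~\ref{lem:logsupport} with $T = t^2$.
\item
The vector $\w \in \N^n$ is obtained from Lemma~\ref{lem:collision}, where~$A$ consists of the exponent vectors of~$f$ and of all monomials $z_j \z^\va$ with $j \in [n]$ and $\va \in V$.
\item
We write $\varphi = \varphi_\w$ and $\theta = \sum_j w_j z_j \partial_j$.
For $\vu \in \Q[\z]^n$ we write $\overline{\vu} = \sum_j w_j z_j u_j$.
\end{itemize}
The derivation~$\theta$ multiplies each monomial~$\z^\va$ by its \emph{weight} $\langle \w,\va\rangle$.
So it increases neither the degree nor the sparsity.
We have $\varphi(f) \ne 0$ and $\overline{\Lambda(g)} = f\,\theta g/g$.

\subsection{The space of closed vectors}\label{sec:closed}

\begin{lemma}[Multiplicities]\label{lem:multiplicity}
Let~$G$ be one of the~$g_i$ or an absolute factor of~$f$, with multiplicity~$e$.
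Then~$G$ does not divide~$\theta G$.
For $0 \le k \le e$, the multiplicity of~$G$ in~$\theta^k f$ is exactly $e-k$.
\end{lemma}

\begin{proof}
Suppose that~$G$ divides~$\theta G$.
Then~$\theta G$ is a scalar multiple of~$G$, so all monomials of~$G$ have the same weight.
Splitting~$f/G$ by weight shows that~$G$ divides the part of~$f$ of any fixed weight.
By the choice of~$\w$, these parts are single terms.
So~$G$ is a scalar multiple of a variable, which we excluded.

For $l \ge 1$ and~$h$ not divisible by~$G$, we have $\theta(G^l h) = G^{l-1}(l h\,\theta G + G\,\theta h)$.
The second factor is not divisible by~$G$.
The claim follows by induction on~$k$.
\end{proof}

Let~$U_0$ be the $\Q$-vector space of all $\vu \in \Q[\z]^n$ such that
\begin{enumerate}\romanitems
\item every entry of~$\vu$ is supported in~$V$,
\item $\vu$ is closed,
\item $\varphi(\overline{\vu})$ is a $\Q$-linear combination of the polynomials $x\,\varphi(f)\, q'/q$, where~$q$ runs over the irreducible factors of~$\varphi(f)$ in~$\Q[x]$.
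\end{enumerate}
A basis of~$U_0$ can be computed by one univariate factorization and linear algebra.
The purpose of condition~(iii) is to exclude solutions that come from factors over~$\Qbar$.

\begin{lemma}[The space $U_0$]\label{lem:U0}
If $g$ divides~$f$ and the entries of~$\Lambda(g)$ are $t^2$-sparse, then $\Lambda(g) \in U_0$.

Conversely, assume that $\Lambda(g_1),\dots,\Lambda(g_r) \in U_0$.
Then every $\vu \in U_0$ such that~$\vu/f$ has simple poles is a $\Q$-linear combination of $\Lambda(g_1),\dots,\Lambda(g_r)$.
\end{lemma}

\begin{proof}
The vector~$\Lambda(g)$ satisfies~(i) by the choice of~$V$, and it is closed.
By~(\ref{eq:chain}), we have $\varphi(\overline{\Lambda(g)}) = x\,\varphi(f)\,\varphi(g)'/\varphi(g)$.
Since~$\varphi(g)$ divides~$\varphi(f)$, condition~(iii) holds.

For the converse, write $\vu/f = \sum_G r_G \nabla G/G$ by Lemma~\ref{lem:ruppert}.
Let $\tr: \Qbar \to \Q$ map an algebraic number to the average of its conjugates.
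This map is $\Q$-linear, is invariant under Galois automorphisms, and is the identity on~$\Q$.
Since~$\vu$ and~$f$ are defined over~$\Q$ and the~$r_G$ are unique, we have $r_{\tau(G)} = \tau(r_G)$ for every Galois automorphism~$\tau$.
So~$\tr(r_G)$ has the same value~$\lambda_i$ for all absolute factors~$G$ of~$g_i$.
Put $\vv = \sum_i \lambda_i \Lambda(g_i) \in U_0$.
Then $\vv/f = \sum_G \tr(r_G) \nabla G/G$.
We show that $\vu = \vv$.

Let $\ord_\xi$ denote the multiplicity of a root $\xi \in \Qbar$.
By~(\ref{eq:chain}),
\[
\frac{\varphi(\overline{\vu})}{x\,\varphi(f)} = \sum_G r_G\, \frac{\varphi(G)'}{\varphi(G)} = \sum_{\xi} \frac{\rho_\xi}{x-\xi},
\qquad\text{where } \rho_\xi = \sum_G r_G \ord_\xi \varphi(G).
\]
By~(iii), all~$\rho_\xi$ are rational.
Hence $\rho_\xi = \tr(\rho_\xi) = \sum_G \tr(r_G) \ord_\xi \varphi(G)$.
The last sum is the corresponding coefficient for~$\vv$.
Therefore $\varphi(\overline{\vu}) = \varphi(\overline{\vv})$.

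Both~$\overline{\vu}$ and~$\overline{\vv}$ are supported in~$A$, where the weights are distinct.
So $\overline{\vu} = \overline{\vv}$, that is,
\[
\sum_G \big(r_G - \tr(r_G)\big)\, \frac{\theta G}{G} = 0 .
\]
By Lemma~\ref{lem:multiplicity}, $\theta G/G$ has a pole at~$G$, and it has no other pole.
Hence $r_G = \tr(r_G)$ for all~$G$, and $\vu = \vv$.
\end{proof}

\subsection{The factors of highest multiplicity}\label{sec:top}

In this section and the next, we assume that $t \ge \sigma(f)$.
Then the entries $(f/g_i)\,\partial_j g_i$ of~$\Lambda(g_i)$ are $t^2$-sparse, so $\Lambda(g_i) \in U_0$ for all~$i$.

If~$f$ is not squarefree, $U_0$ may contain vectors with poles of higher order.
We remove them by divisibility tests with the derivatives~$\theta^k f$.
For this we need the quotients to be sparse.
Expanding~$\theta^k f$ by the product rule gives a bound that is exponential in~$k$.
We get a polynomial bound by interpolating in the exponent.

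\begin{lemma}[Sparse quotients]\label{lem:quotients}
If $k < e_i$, then $\theta^k f/g_i$ is a $d^4t^5$-sparse polynomial.
If $i \ne j$ and $k < \min(e_i,e_j)$, then so is $\theta^k f/(g_i g_j)$.
\end{lemma}

\begin{proof}
Let $g = g_i$, $e = e_i$, and $0 \le l < e$.
For every $\nu \in \N$ we have $\theta^l(g^\nu) = g^\nu\, C_l(\nu)$, where
\[
C_0(\nu) = 1, \qquad C_{l+1}(\nu) = \nu\,\frac{\theta g}{g}\, C_l(\nu) + \theta\, C_l(\nu).
\]
Thus~$C_l$ is a polynomial in~$\nu$ of degree at most~$l$, with coefficients in~$\Q(\z)$.
By Lagrange interpolation, there are $\alpha_0,\dots,\alpha_l \in \Q$ with $C_l(e) = \sum_{\nu=0}^l \alpha_\nu C_l(\nu)$.
Multiplying by~$g^{e-1}$ gives
\[
\frac{\theta^l(g^e)}{g} = \sum_{\nu=0}^{l} \alpha_\nu\; g^{e-1-\nu}\; \theta^l(g^\nu).
\]
The polynomials~$g^{e-1-\nu}$ and~$g^\nu$ divide~$f$, so they are $t$-sparse.
As $l+1 \le d$, the polynomial $\theta^l(g^e)/g$ is $dt^2$-sparse.

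Now write $f = g_i^{e_i} g_j^{e_j} h$.
By the Leibniz rule, $\theta^k f/(g_ig_j)$ is a linear combination of the at most $(k+1)^2 \le d^2$ products
\[
\frac{\theta^{k_1}(g_i^{e_i})}{g_i} \cdot \frac{\theta^{k_2}(g_j^{e_j})}{g_j} \cdot \theta^{k_3} h, \qquad k_1+k_2+k_3 = k .
\]
Each of them has at most $(dt^2)^2\, t$ terms.
The same argument with $f = g_i^{e_i} h$ shows that $\theta^k f/g_i$ has at most $d \cdot dt^2 \cdot t$ terms.
\end{proof}

Fix a basis $\vu^{(1)},\vu^{(2)},\dots$ of~$U_0$.
For $k \in [d]$ and $j \in [n]$, apply Lemma~\ref{lem:division} with
\[
B = f, \qquad A_l = \theta^k f \cdot u^{(l)}_j, \qquad T = d^4t^7, \qquad D = 2d .
\]
Via the basis, we view the result as a subspace $Z_{k,j} \subseteq U_0$.
For $k \in [d]$, define
\begin{equation}\label{eq:Uk}
U_k = \bigcap_{k'=1}^{k}\; \bigcap_{j=1}^n Z_{k',j} .
\end{equation}

\begin{lemma}[Highest multiplicity]\label{lem:top}
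Let $E = \max_i e_i$.
Then~$E$ is the least~$k$ with $U_k = 0$, and the vectors~$\Lambda(g_i)$ with $e_i = E$ form a basis of~$U_{E-1}$.
\end{lemma}

\begin{proof}
For $1 \le k < e_i$, the quotient
\[
\frac{\theta^k f \cdot \Lambda(g_i)_j}{f} = \frac{\theta^k f}{g_i}\; \partial_j g_i
\]
is a $d^4t^6$-sparse polynomial by Lemma~\ref{lem:quotients}.
So $\Lambda(g_i) \in Z_{k,j}$.
Therefore $\Lambda(g_i) \in U_k$ for all $0 \le k < e_i$, and $U_k \ne 0$ for $k < E$.

Conversely, let $\vu \in U_k$, and let~$G$ be an absolute factor of multiplicity~$e$.
Put $l = \min(e,k)$.
Then $\theta^l f \cdot \vu/f$ is a vector of polynomials.
This is trivial for $l=0$, and it is property~(i) of Lemma~\ref{lem:division} otherwise.
By Lemma~\ref{lem:multiplicity}, the pole order of~$\vu/f$ at~$G$ is at most $e-l = \max(e-k,0)$.

For $k = E$, the vector~$\vu/f$ has no poles.
Since the entries of~$\vu$ have degree less than~$\deg f$, we get $\vu = 0$.
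For $k = E-1$, it has simple poles, so $\vu = \sum_i \lambda_i \Lambda(g_i)$ by Lemma~\ref{lem:U0}.
If $e_i < E$, there is no pole at the absolute factors of~$g_i$, so $\lambda_i = 0$.
Finally, the~$\Lambda(g_i)$ are linearly independent by the uniqueness in Lemma~\ref{lem:ruppert}.
\end{proof}

\subsection{Separating the factors}\label{sec:separate}

Number the factors so that $g_1,\dots,g_m$ are those of multiplicity~$E$.
We know the span of $\Lambda(g_1),\dots,\Lambda(g_m)$, but not these vectors.
We tell them apart by their products: the logarithmic derivatives of two different factors multiply to a function with simple poles, whereas a square has a double pole.

\begin{lemma}[Separation]\label{lem:separate}
From~$E$ and a basis of~$U_{E-1}$ we can compute nonzero rational multiples of $\Lambda(g_1),\dots,\Lambda(g_m)$ in polynomial time.
\end{lemma}

\begin{proof}
Let the basis be $\vv_1,\dots,\vv_m$.
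By Lemma~\ref{lem:top}, we have $\vv_k = \sum_i M_{ik}\, \Lambda(g_i)$ for an unknown invertible matrix $M \in \Q^{m\times m}$.
Put $f^* = \theta^{E-1} f$.
By Lemma~\ref{lem:multiplicity}, each of $g_1,\dots,g_m$ has multiplicity exactly~$1$ in~$f^*$.
For $X \in \Q^{m\times m}$, define
\[
\Phi(X) = \sum_{k,l} X_{kl}\; f^*\, \overline{\vv_k}\; \overline{\vv_l} .
\]
Then
\begin{equation}\label{eq:quadratic}
\frac{\Phi(X)}{f^2} = \sum_{i,j} (MXM^{\top})_{ij}\; \frac{f^*\; \theta g_i\; \theta g_j}{g_i\, g_j} .
\end{equation}
For $i \ne j$, the fraction in~(\ref{eq:quadratic}) is a $d^4t^7$-sparse polynomial by Lemma~\ref{lem:quotients}.
For $i = j$, its reduced denominator is~$g_i$, since~$g_i$ does not divide~$\theta g_i$.
Hence~$f^2$ divides~$\Phi(X)$ if and only if~$X$ lies in the space
\[
N = \set{X}{MXM^\top \text{ has zero diagonal}} .
\]
Moreover, $N$ is spanned by the matrices~$X$ for which $MXM^\top$ has a single nonzero entry, off the diagonal.
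For these, the quotient $\Phi(X)/f^2$ is $d^4t^7$-sparse.

We apply Lemma~\ref{lem:division} to $B = f^2$ and the~$m^2$ polynomials $f^*\,\overline{\vv_k}\;\overline{\vv_l}$, with $T = d^4t^7$ and $D = 3d$.
The result is contained in~$N$ by property~(i), and it contains a spanning set of~$N$ by property~(ii).
So it equals~$N$.

Let~$\mu_i^\top$ be the $i$-th row of~$M$.
With respect to the entrywise inner product of matrices, $(MXM^\top)_{ii} = \langle X, \mu_i\mu_i^\top\rangle$.
Therefore
\[
N^\perp = \spn\{\mu_1\mu_1^\top, \dots, \mu_m\mu_m^\top\} = \set{M^\top \Delta\, M}{\Delta \text{ diagonal}} .
\]
We finish by simultaneous diagonalization, as in tensor decomposition~\cite{LRA93}.
Compute a basis $Y_1,\dots,Y_m$ of~$N^\perp$, and let
\[
Y(\gamma) = \sum_{l=1}^m \gamma^{l-1}\, Y_l = M^\top \diag\big(\delta_1(\gamma),\dots,\delta_m(\gamma)\big)\, M .
\]
Because the~$Y_l$ form a basis, the~$\delta_i$ are linearly independent polynomials of degree less than~$m$.
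So we find $\gamma_0 \in \{0,\dots,m^2\}$ such that~$Y(\gamma_0)$ is invertible.
The polynomials $\delta_i(\gamma)/\delta_i(\gamma_0)$ are pairwise distinct.
So we find $\gamma_1 \in \{0,\dots,m^3\}$ such that
\[
Y(\gamma_0)^{-1}\, Y(\gamma_1) = M^{-1} \diag\Big(\frac{\delta_1(\gamma_1)}{\delta_1(\gamma_0)},\dots,\frac{\delta_m(\gamma_1)}{\delta_m(\gamma_0)}\Big)\, M
\]
has~$m$ distinct eigenvalues.
They are rational, and we compute them by factoring the characteristic polynomial.
The eigenvectors are the columns of~$M^{-1}$, up to scalars.
This proves the claim, because $\sum_k (M^{-1})_{ki}\, \vv_k = \Lambda(g_i)$.
\end{proof}

\begin{lemma}[Recovering a factor]\label{lem:recover}
From a nonzero rational multiple of~$\Lambda(g_i)$ we can compute~$g_i$ in polynomial time.
\end{lemma}

\begin{proof}
Let $g = g_i$.
By~(\ref{eq:euler}), we can rescale the given vector to $\vv = \Lambda(g)/\deg g$.
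For $\delta = 1,\dots,d$, we apply Lemma~\ref{lem:integration} to $\vu = \delta \vv$ and stop at the first success.

If~$h$ is a nonzero solution for some~$\delta$, then $\deg(g)\, \nabla h/h = \delta\, \nabla g/g$.
So $h^{\deg g}/g^{\delta}$ is constant.
Since~$g$ is irreducible, $\deg g$ divides~$\delta$.
Hence all calls with $\delta < \deg g$ fail.
For $\delta = \deg g$, the $t$-sparse polynomial~$g$ is a solution, so the call returns a scalar multiple of~$g$.
\end{proof}

\subsection{Polynomials with sparse divisors}

We now put the steps together.

\begin{theorem}[Sparse divisors]\label{thm:main}
Let $0 \ne f \in \calP(n,d)$ have coefficients of bit length at most~$b$, and let $t \ge \sigma(f)$.
Given $n$, $d$, $t$, and~$f$, either as a list of terms or as a blackbox, we can compute all irreducible factors of~$f$ over~$\Q$ with their multiplicities in deterministic time $\poly(n,d,t,b)$.
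\end{theorem}

\begin{proof}
Since~$f$ is $t$-sparse, we can obtain its terms from a blackbox by Theorem~\ref{thm:KS}.
We then run Algorithm~\ref{algo:factor}.

\begin{algorithm}[htb]
\caption{{\sc Sparse-Divisor-Factorization}}\label{algo:factor}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{$0 \ne f \in \calP(n,d)$ and $t \ge \sigma(f)$.}
\Output{The irreducible factors of $f$ and their multiplicities.}
\BlankLine
Divide $f$ by its largest monomial divisor $\z^\va$, and let $L = \set{(z_j,a_j)}{a_j > 0}$\;
\While{$f$ is not constant}{
Scale $f$ to a primitive integer polynomial\;
Compute $V$, $\w$, and $U_0$ \tcc*[r]{see Section~\ref{sec:closed}}
Compute $U_1,\dots,U_d$ as in~(\ref{eq:Uk}), and let $E$ be the least $k$ with $U_k = 0$\;
Compute multiples of $\Lambda(g_1),\dots,\Lambda(g_m)$ from $U_{E-1}$ \tcc*[r]{by Lemma~\ref{lem:separate}}
\For{$i \in [m]$}{
Compute $g_i$ and add $(g_i,E)$ to $L$ \tcc*[r]{by Lemma~\ref{lem:recover}}
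}
Replace $f$ by $f/(g_1 \cdots g_m)^E$\;
}
\Return{$L$}
\end{algorithm}

At the start of each round, the current polynomial divides the input and is not divisible by a variable.
So its divisor sparsity is at most~$t$, and Sections~\ref{sec:closed} to~\ref{sec:separate} apply to it.
By Lemmas~\ref{lem:top}, \ref{lem:separate}, and~\ref{lem:recover}, the round finds exactly its irreducible factors of the highest multiplicity, together with this multiplicity.
Then it removes them.
Hence the output is correct, and there are at most~$d$ rounds.

For the running time, note that the current polynomial after scaling is an integer divisor of the input with its denominators cleared.
By Lemma~\ref{lem:mahler}, its coefficients have bit length $\poly(n,d,t,b)$, with a bound that does not grow from round to round.
A round consists of a constant number of stages.
Each stage makes polynomially many calls to polynomial-time procedures, on inputs produced by earlier stages.
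In particular, each~$U_k$ is computed directly as one intersection of the spaces~$Z_{k',j}$.

For the last line of the loop, we scale the~$g_i$ to primitive integer polynomials and divide by one~$g_i$ at a time, using long division in a monomial order.
Every quotient is an integer divisor of the current polynomial.
So each division takes at most~$t$ steps, and Lemma~\ref{lem:mahler} bounds the numbers involved.
\end{proof}

\begin{rem}
For squarefree~$f$ not divisible by a variable, the first round finds all the factors.
Its analysis only uses that~$f$ and the polynomials $g_i$, $f/g_i$, and $f/(g_ig_j)$ are $t$-sparse.
\end{rem}

\subsection{Applications}

The first application solves Challenge~\ref{ch:product} for a constant number of factors.

\begin{corollary}[Products of sparse polynomials]\label{cor:product}
Let $f \in \calP(n,d)$ be a product of at most~$k$ irreducible $s$-sparse polynomials, not necessarily distinct.
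Given $n,d,s,k$ and a blackbox for~$f$, we can compute these polynomials in deterministic time $\poly(n,d,s^k,b)$.
\end{corollary}

\begin{proof}
Every divisor of~$f$ is a scalar times a product of at most~$k$ of these polynomials.
So $\sigma(f) \le s^k$, and Theorem~\ref{thm:main} applies.
\end{proof}

The second application follows by taking $t = \xi(s,n,d)$ in Theorem~\ref{thm:main}.

\begin{corollary}[Sparsity bounds give algorithms]\label{cor:bound}
Let~$\mathcal{C}$ be a class of nonzero polynomials over~$\Q$.
Let~$\xi$ be an efficiently computable function with $\sigma(f) \le \xi(s,n,d)$ for all $f \in \mathcal{C} \cap \Csp(s,n,d)$.
Then these polynomials can be factored in deterministic time $\poly(n,d,\xi(s,n,d),b)$.
\end{corollary}

Von zur Gathen and Kaltofen~\cite{GK85} asked whether the factors of a sparse polynomial are always of quasi-polynomial size.
By Corollary~\ref{cor:bound}, such a bound for all divisors would by itself give a deterministic quasi-polynomial-time factoring algorithm.
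The corresponding implication in~\cite{BSV20} requires small individual degrees.

For the third application, recall that the \emph{Newton polytope} of~$f$ is the convex hull of~$\supp(f)$.
It is \emph{saturated} if all its lattice points belong to~$\supp(f)$.
This holds for multilinear polynomials and for many families of unbounded degree, for example Schur polynomials; see~\cite{MTY19}.

\begin{corollary}[Few lattice points]\label{cor:newton}
Given $0 \ne f \in \calP(n,d)$ and a bound~$t$ on the number of lattice points of its Newton polytope, we can factor~$f$ in deterministic time $\poly(n,d,t,b)$.
In particular, polynomials with a saturated Newton polytope can be factored in deterministic polynomial time.
\end{corollary}

\begin{proof}
Let $f = gh$ and $\va \in \supp(h)$.
The Newton polytope of~$f$ is the Minkowski sum of those of~$g$ and~$h$, so it contains $\va + \supp(g)$.
Hence $\sigma(f) \le t$.
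In the saturated case we can take $t = \sparse(f)$.
\end{proof}

\subsection{A gap test for irreducibility}

To certify that~$f$ is reducible, a single sparse splitting is enough.

\begin{theorem}[Gap test]\label{thm:gap}
There is a deterministic algorithm that, given~$t$ and a nonconstant $f \in \Csp(t,n,d)$, runs in time $\poly(n,d,t,b)$ and
\begin{itemize}
\item accepts if~$f$ is irreducible over~$\Q$,
\item rejects if $f = gh$ for two nonconstant $t$-sparse polynomials $g,h \in \Q[\z]$.
\end{itemize}
\end{theorem}

\begin{proof}
If a variable divides~$f$, we accept if and only if $\deg f = 1$.
Otherwise we compute~$U_0$ as in Section~\ref{sec:closed}, where no bound on~$\sigma(f)$ was used.
By Lemma~\ref{lem:U0}, it contains $\Lambda(f) = \nabla f$.
We reject if $\dim U_0 > 1$, or if the algorithm of Lemma~\ref{lem:integration} succeeds on $\vu = (\delta/\deg f)\, \nabla f$ for some integer $1 \le \delta < \deg f$.
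Otherwise we accept.

Let~$f$ be irreducible.
Then~$\vu/f$ has simple poles for every~$\vu$, and $U_0 = \Q\, \nabla f$ by Lemma~\ref{lem:U0}.
A successful integration would give a polynomial whose $(\deg f)$-th power is a scalar multiple of~$f^\delta$.
This is impossible for $1 \le \delta < \deg f$.
So we accept.

Let $f = gh$ as in the statement.
Then $\Lambda(g) = h \nabla g \in U_0$ by Lemma~\ref{lem:U0}.
If $\dim U_0 = 1$, then~$\Lambda(g)$ is a multiple of~$\nabla f$, and $\Lambda(g) = (\deg g/\deg f)\, \nabla f$ by~(\ref{eq:euler}).
So~$g$ solves~(\ref{eq:integration}) for $\delta = \deg g$, and the integration succeeds.
In both cases we reject.
\end{proof}

\section*{Conclusion}

Over~$\Q$, a bound on the sparsity of the divisors is all that is needed to factor deterministically.
The following problems remain.

\begin{enumerate}
\item
Solve Challenge~\ref{ch:product} for an unbounded number of factors.
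The cofactors~$f/g_i$ may then be dense, and with them the vectors~$\Lambda(g_i)$.

\item
Let~$f$ and~$g$ be sparse polynomials over~$\Q$ such that~$g$ divides~$f$, and let~$g$ be irreducible or a product of two irreducible polynomials.
Is~$f/g$ sparse, up to a polynomial in the sparsities and the degree?
By the remark after Theorem~\ref{thm:main}, a positive answer would let us factor, in polynomial time, every squarefree sparse polynomial whose irreducible factors are sparse.

\item
Close the gap in Theorem~\ref{thm:gap}.
Our test may accept a reducible polynomial when every splitting of it has a dense part.

\item
Extend Theorem~\ref{thm:main} to fields of small characteristic.
There, derivatives no longer determine multiplicities, and a logarithmic derivative no longer determines a polynomial.
\end{enumerate}

\end{document}
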